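\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\bA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bx}{\mathbf x}
\newcommand{\btau}{\boldsymbol\tau}
\newcommand{\se}{\mathsf e}
\newcommand{\sfl}{\mathsf l}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\Res}{Res}

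\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title[All quantum corrections for moduli of stable bundles]
{All quantum corrections for the moduli spaces of stable bundles
over a Riemann surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute all genus zero Gromov--Witten invariants, with arbitrary
insertions and descendants, of the moduli space of stable bundles of any
rank and coprime degree with fixed determinant over a Riemann surface of
genus $g\geq2$. They are extracted from an explicit series built from the
Bethe equations of the periodic Toda chain. In particular we obtain every
correction term in the quantum product of any two cohomology classes. In
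rank two this leads to a residue formula involving the Mathieu equation,
and to a recursion in $g$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a compact Riemann surface $\Sigma$ of genus $g\geq2$, coprime integers
$r\geq2$ and $d$, and a line bundle $\Lambda$ of degree $d$ on $\Sigma$.
The stable bundles of rank $r$ and determinant $\Lambda$ form a smooth Fano
variety $M$ of dimension $(r^2-1)(g-1)$. If $\alpha$ is the positive
generator of $H^2(M;\ZZ)$, then $c_1(M)=2\alpha$.

Cohomology has rational coefficients, and $(\,,)$ is the Poincar\'e
pairing. We write $\langle\cdots\rangle_D$ for the genus zero
Gromov--Witten invariants of curves of $\alpha$-degree $D$, and $\bar\psi$
for the cotangent class at a marked point. For a formal point
$t\in H^*(M)$, the quantum product $\star_t$ and the operator $R_t$ are
defined by
\begin{align}
(a\star_t b,c)&=\sum_{D,k}\frac{q^D}{k!}
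 \langle a,b,c,t,\overset{(k)}{\ldots},t\rangle_D,\notag\\
(R_ta,b)&=(a,b)+\sum_{(D,k)\neq(0,0)}\frac{q^D}{k!}
 \Big\langle\frac{a}{-z-\bar\psi},b,t,\overset{(k)}{\ldots},t\Big\rangle_D.
 \label{eq:R}
\end{align}
The coordinates of odd classes are odd variables. The topological recursion
relation gives
\begin{equation}\label{eq:ode}
-z\,\partial_bR_t=(b\,\star_t)\circ R_t ,
\end{equation}
so $R_t$ determines $\star_t$, and hence all genus zero invariants with
descendants. The small quantum product is $\star=\star_0$. The coefficient
of $q^D$ in $a\star b$ is the $D$-th quantum correction to the cup product.

For $r=2$, Mu\~noz~\cite{M1} computed the invariants of lines and deduced
the first correction to the relations among the natural generators. He then
found these relations completely~\cite{M2}, confirming a prediction
of~\cite{BJSV}. As he stresses in~\cite{M3}, a presentation of the ring does
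not say which cohomology class a given quantum monomial is. It therefore
does not give the three-point invariants of arbitrary classes. Those were
computed for $g=2$ in~\cite{Don} and for $g=3$ in~\cite{M3}. Still for
$r=2$, Belmans, Galkin and Mukhopadhyay~\cite{BGM} obtained the one-point
descendants of the point class for all $g$. Also, the embedding of $M$ in a
Grassmannian~\cite{DR} makes the methods of~\cite{BCK} available for the
ambient classes, though not for the odd ones. For $r>2$ there are partial
results on the corresponding instanton Floer ring~\cite{DX,DIS}.

Our aim is to compute $R_t$ for all $r$, $d$ and $g$. We define a linear
map $\cI$ on the algebra of tautological classes and evaluate it in closed
form (theorem~\ref{thm:I}). The main result, theorem~\ref{thm:main},
expresses $R_t$ in terms of $\cI$ by a formula which is a finite sum in each
order. Thus we get the quantum corrections of every degree, for arbitrary
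classes and any number of marked points. This solves the problem
of~\cite{M3} for every genus of $\Sigma$ and every rank
(corollary~\ref{cor:small}). Invariants of curves of positive genus in $M$
are not treated.

The method draws on several sources. The map $\cI$ is a big $I$-function in
the sense of quasimap theory~\cite{CKM,CK}. Quasimaps were compared with
stable maps by Zhou~\cite{Zhou} for GIT quotients, and by
Nesterov~\cite{Nes} for moduli of sheaves on surfaces. Their hypotheses do
not literally cover $M$, so we prove the case we need. We use a master
space, as Zhou does, but replace his entangled tails by hyperplane sections
in the manner of~\cite{FP}. Localisation to symmetric products followed by
Lagrange inversion goes back to~\cite{MO}; see~\cite{OSX} for hyperquot
schemes, and~\cite{Sch} for a closely analogous evaluation by Bethe roots on
local curves. Our Bethe equations are known from gauge
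theory~\cite{NS,Pog,BF2}, where a related determinant appears~\cite{BF1}. The
passage from $\cI$ to $R_t$ is a Birkhoff factorisation, as in~\cite{CG}.

Section~\ref{sec:classical} fixes notation for the ordinary cohomology.
Section~\ref{sec:curves} relates rational curves in $M$ to filtered bundles
on $\Sigma$ and defines $\cI$, which is evaluated in section~\ref{sec:I}.
The main theorem is in section~\ref{sec:quantum}. Section~\ref{sec:two}
makes the case $r=2$ more explicit.

\section{Classical cohomology ring of $M$}\label{sec:classical}

Let $\fX$ be the stack of coherent sheaves on $\Sigma$ of rank $r$ and
determinant isomorphic to $\Lambda$, rigidified by the scalars. It is
smooth, and it has open substacks $M\subset\fB\subset\fX$, where $\fB$
parametrises vector bundles. By coprimality there is a universal sheaf $\cU$
on $\Sigma\times\fX$. Define $p_m\in H^{2m}(\Sigma\times\fX)$ by
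\[
\ch(\cU)\,e^{-c_1(\cU)/r}=\sum_m p_m/m! .
\]
Let $\bA$ be the free graded commutative algebra on the K\"unneth components
of $p_2,\dots,p_r$. It maps to $H^*(\fX)$. By~\cite{AB},
$\bA\cong H^*(\fB)$, and the restriction $f\mapsto f|_M$ is onto $H^*(M)$.
Degrees are complex degrees, and $\deg z=1$, $\deg q=2$.

The class $\alpha=-\frac r2\int_\Sigma p_2$ is the first Chern class of the
determinant line bundle $\Theta$ on $\fX$. The tangent complex $T_\fX$ has
$K$-theory class $\chi(\mathcal O)-\chi(\cU,\cU)$, so $c_1(T_\fX)=2\alpha$.
A sheaf $E$ is semistable if and only if $H^*(E\otimes G)=0$ for some bundle
$G\neq0$~\cite{Fal}. The associated theta functions give an integer $\ell$
and a finite dimensional space $V\subset H^0(\fX,\Theta^\ell)$ whose common
zero locus is exactly $\fX\setminus M$.

Bold letters denote classes on a product $\Sigma\times X$, and the same plain
letter denotes the restriction to $\mathrm{pt}\times X$. Functions of bold
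classes are defined by Taylor expansion around the plain ones. Let a line
bundle $L$ have $c_1(L)=\mathbf v=v+\xi+m[\Sigma]$, with
$\xi\in H^1(\Sigma)\otimes H^1(X)$ and with $v$ an invertible equivariant
class. By Riemann--Roch, the Euler class of $R\Gamma(\Sigma,L)$ is
\begin{equation}\label{eq:e}
\se(\mathbf v)=v^{m+1-g}\exp\Big(\frac1{2v}\int_\Sigma\xi^2\Big)
=v^{1-g}\exp\int_\Sigma\sfl(\mathbf v),\qquad \sfl(v)=v\log v-v .
\end{equation}

We shall describe elements of $\bA$ through split bundles. Given integers
$d_1,\dots,d_r$ with sum $d$, put $\delta_k=d_k-d/r$. The sums
$E=L_1\oplus\dots\oplus L_r$ with $\deg L_k=d_k$ define a map
$X_\delta=\Jac^{r-1}\times B(\CC^*)^{r-1}\to\fB$. For a symplectic basis
$\{\gamma_j\}$ of $H^1(\Sigma)$, write
\[
\bx_k=c_1(L_k)-c_1(E)/r=x_k+\xi_k+\delta_k[\Sigma],\qquad
\xi_k=\sum_j\gamma_j\otimes\phi_{kj}.
\]
The ring $H^*(X_\delta)$ is generated by the $x_k$ and $\phi_{kj}$, subject
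only to $\sum_kx_k=\sum_k\phi_{kj}=0$.

\begin{lem}\label{lem:split}
The pull-back $f_\delta$ of $f\in\bA$ to $X_\delta$ is a polynomial in
$\delta$ of degree at most $\deg f$, and this polynomial determines $f$.
\end{lem}

\begin{proof}
The K\"unneth components of $p_m=\sum\bx_k^m$ are
\[
\sum x_k^m,\qquad m\sum x_k^{m-1}\phi_{kj},\qquad
m\sum x_k^{m-1}\delta_k+\binom m2\sum x_k^{m-2}\int_\Sigma\xi_k^2 .
\]
Those of the first kind are algebraically independent. By Vandermonde's
determinant, the others are obtained from the $\phi_{kj}$ and $\delta_k$ by
a change of variables which is invertible over $\QQ(x)$.
\end{proof}

\section{Rational curves and quasimaps}\label{sec:curves}

In this section a \emph{curve} is a connected nodal curve of genus zero with
smooth marked points, which are \emph{heavy} or \emph{light}. Only light
points may coincide. Nodes and heavy points are called \emph{special}. A
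\emph{quasimap} is a map $\varphi:C\to\fX$ sending the generic and the
special points to $M$. The points not sent to $M$ are its \emph{base
points}, and its degree is $\int_C\alpha$. The sections in $V$ show that
each component either has positive degree or is contracted to a point of
$M$.

For a filtration $\dots\subset E_i\subset E_{i+1}\subset\cdots$ of $E\in\fB$
by subsheaves, with $E_i=0$ for $i\ll0$ and $E_i=E$ for $i\gg0$, put
\begin{equation}\label{eq:deg}
\deg E_\bullet=\sum_i(d\rk E_i-r\deg E_i).
\end{equation}
If $E$ is stable, each $E_i\neq0,E$ contributes at least $1$.

\begin{lem}\label{lem:basic}
\textup{(a)} Let $U$ be a regular scheme of dimension two and $u$ a closed
point. A map $U\setminus u\to\fX$ sending the generic point to $M$ extends
uniquely to $U$.

\textup{(b)} For a family of curves over a base of finite type, the
quasimaps of degree $D$ form an algebraic space, separated and of finite
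type over the base, with relative perfect obstruction theory
$R\Gamma(C,\varphi^*T_\fX)$.
\end{lem}

\begin{proof}
(a) The family of sheaves on $\Sigma\times(U\setminus u)$ is torsion free,
so its direct image on $\Sigma\times U$ is coherent. A regular system of
parameters at $u$ is a regular sequence on the direct image, which is
therefore flat over $U$. Any flat extension has depth at least two along
$\Sigma\times u$, so it equals the direct image.

(b) Quasimaps have no automorphisms, since $M$ is a scheme. Separatedness
follows from that of $M$ and from (a). The complex $\varphi^*T_\fX$ has
amplitude $[-1,0]$ and is generically a bundle. So it is a sheaf, and its
cohomology lies in degrees $0$ and $1$.

For boundedness we may take $C=\PP^1$. Let $\cF$ be the family of sheaves,
and $\cE$ the family of stable bundles which agrees with it generically.
After a twist, $\cF\subset\cE$ and $\cF\not\subset\cE(-b)$ for all $b\in C$.
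At a base point $b$ with local coordinate $\zeta$, let $E_i$ be the image of
$\zeta^{-i}\cF\cap\cE$ in $E=\cE_b$. Near $b$ the sheaf $\cE/\cF$ has a
filtration with quotients $E/E_i$, $i\geq0$. Riemann--Roch gives
$D=D'+\sum_b\deg E_\bullet$, where $D'$ is the degree of the map defined by
$\cE$. Hence $D'\leq D$, and $\cE/\cF$ has one of finitely many Hilbert
polynomials.
\end{proof}

As for stable maps~\cite{Beh,CKM}, the resulting virtual classes commute
with base change, split along nodes, and pull back when a light point is
forgotten.

Choose $s_1,\dots,s_K\in V$ such that any $\dim V$ of them are independent.
Call $s_j$ \emph{good} for a quasimap if it does not vanish identically on
any component. Suppose that a family of curves has $K$ groups of light
points, forming divisors $Y_1,\dots,Y_K$. Let $\cZ$ be the space of
quasimaps of degree $D$ with $s_j|_{Y_j}=0$ for all $j$. It is the zero
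locus of a section of $\bigoplus_jH^0(\varphi^*\Theta^\ell|_{Y_j})$, so it
has a virtual class. If $s_j$ is good at a point of $\cZ$ and
$\deg Y_j=\ell D$, then $Y_j$ is the divisor of $s_j$.

\begin{lem}\label{lem:Z}
Suppose that $D\leq D_0$ and that the dual trees of the curves have at most
$c$ ends. Put $K_0=((c+1)D_0+1)\dim V$. For each quasimap, all but at most
$K_0$ of the $s_j$ are good. If more than $2K_0$ of the $Y_j$ have degree
$\ell D$, then $\cZ$ is proper over the base.
\end{lem}

\begin{proof}
Consider more generally a contraction of curves $\tilde C\to C$, with $C$ in
the family, and a quasimap of degree at most $D_0$ on $\tilde C$. At most
$D_0$ components of $\tilde C$ have positive degree. Delete from the dual
tree of $C$ the components and nodes onto which they map. At most $cD_0+1$
connected pieces remain, and each is sent to one point of $M$. Fewer than
$\dim V$ of the $s_j$ vanish at a given point of $M$. So at most $K_0$ of
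them vanish identically on some component of $C$.

Now take a family $\mathcal C$ over a discrete valuation ring, with a point
of $\cZ$ on the generic fibre. After base change, the irreducible components
of $\mathcal C$ are normal, and the rational map to $M$ extends to a nodal
model dominating $\mathcal C$, where it has degree at most $D$. Apply the
first paragraph to both fibres. We find $j$ with $\deg Y_j=\ell D$ such that
$s_j$ does not vanish at the generic points of either fibre. The rational
map from each component of $\mathcal C\setminus Y_j$ to the affine variety
$\{s_j\neq0\}\subset M$ is then regular in codimension one, hence regular.
These maps agree along the nodal sections. By lemma~\ref{lem:basic}(a) the
quasimap extends over the remaining points, which lie in $Y_j$ and so are
not special. The equations of $\cZ$ persist in the limit.
\end{proof}

Call a component \emph{stable} if it has at least three special points, or
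has two special points and either positive degree or a light point. We use
three moduli stacks of objects of degree $D$ with $k$ light points, where
$m\geq2$:
\begin{itemize}
\item $\cQ_{m|k}(D)$ parametrises quasimaps with $m$ heavy points and all
components stable.
\item $\cM_{m|k}(D)$ parametrises maps to $M$ with $m$ heavy points and all
contracted components stable.
\item $\cG_k(D)$ parametrises quasimaps with one heavy point and one
component identified with $\PP^1$, whose only special point is $\infty$. All
other components are stable.
\end{itemize}
In each case, adding a light point gives the universal curve. The stack
$\cM_{m|0}(D)$ is the space of stable maps.

\begin{lem}\label{lem:proper}
$\cQ_{m|k}(D)$ and $\cG_k(D)$ are proper Deligne--Mumford stacks.
\end{lem}

\begin{proof}
Add $K\gg0$ groups of $\ell D$ light points and impose the equations of
$\cZ$. Each component of positive degree then has a light point. So we
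obtain the space $\cZ$ over one of Hassett's projective spaces of weighted
pointed curves~\cite{Has}. The weights are $1$ on heavy points and very
small on light points; for $\cG_k(D)$ we also mark $0,1\in\PP^1$ with weight
$2/3$. By lemma~\ref{lem:Z}, $\cZ$ is proper.

It surjects onto the original stack. Indeed, if $s_j$ vanishes at a special
point, insert a contracted component there and put $Y_j$ on it. Otherwise
let $Y_j$ be the divisor of $s_j$.

Finally, consider two families over a discrete valuation ring and an
isomorphism of their generic fibres. Choose $s\in V$ which vanishes at no
special point of either family, and mark its zeros after a base change. The
curves become weighted stable, so the isomorphism of curves extends. By
lemma~\ref{lem:basic}(b) it respects the quasimaps. The same marking shows
that automorphism groups are finite.
\end{proof}

\begin{prop}\label{prop:wall}
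For $a_1,\dots,a_m\in H^*(M)$ and $k\geq0$, the class
$\bar\psi_1^k\prod ev_i^*a_i$ has the same virtual integral over
$\cQ_{m|0}(D)$ and over $\cM_{m|0}(D)$.
\end{prop}

\begin{proof}
We may assume $D>0$. Take $D_0=D$ and $c=m+3\ell D$ in lemma~\ref{lem:Z},
and $K>3\max(K_0,\ell D\dim V)$. Add to both spaces light points $y_{ji}$,
for $1\leq j\leq K$ and $1\leq i\leq\ell D$, and impose the equations of
$\cZ$. Their Euler class is the product of the first Chern classes of the
lines $\Theta^\ell(-y_{j1}-\dots-y_{ji})|_{y_{j,i+1}}$, $0\leq i<\ell D$.
Forgetting $y_{j,i+1}$ turns the insertion $a\bar\psi_1^k$ into
\[
(\ell D-i)\,a\bar\psi_1^k+\ell\alpha a\,\bar\psi_1^{k-1},
\]
the last term being absent for $k=0$. This operation is invertible, and it
is the same for both spaces. So it suffices to compare the integrals over
the two zero loci.

On these loci, and on $\cZ$ for any family with at most $c$ ends, the
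following hold.
\begin{itemize}
\item[(i)] A base point, or a component of positive degree, carries more
than $K/2$ light points, since it carries one for each good $s_j$.
\item[(ii)] Any other point or component carries fewer than $K/3$ light
points, since fewer than $\dim V$ of the $s_j$ vanish there.
\end{itemize}
Let $\overline M_w$ be the Hassett space with weight $1$ on heavy points and
weights $0<w_{ji}\leq3/K$ on light points. Its curves have at most $c$ ends.
Let $N(w)$ be the integral over the corresponding space $\cZ$. For very
small weights, $\cZ$ is the zero locus in $\cQ_{m|K\ell D}(D)$. For weights
at least $2/K$, (i) excludes base points, and (i) and (ii) together identify
$\cZ$ with the zero locus in $\cM_{m|K\ell D}(D)$. We show that $N(w)$ is
constant.

Along a general path of weights, the moduli problem changes only when the
weights of a single set $S$ of light points add up to $1$. On one side,
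$\overline M_{w^-}$ contains the smooth locus $\Delta$, of codimension
$|S|-1$, where the points of $S$ coincide. On the other side,
$\overline M_{w^+}$ is the blow-up along $\Delta$~\cite{Has,BM}. Let
$\mathbb M$ be the blow-up of $\overline M_{w^-}\times\PP^1$ along
$\Delta\times0$. Let $\CC^*$ act through $\PP^1$, with equivariant parameter
$\lambda$. The fixed components are $\overline M_{w^-}$,
$\overline M_{w^+}$ and a copy of $\Delta$ of codimension $|S|$.

Pull back the universal curve to $\mathbb M$, and blow up the common
position of the points of $S$ over the exceptional divisor. This gives an
equivariant family with at most $c$ ends, which restricts to the universal
families on $\overline M_{w^\pm}$. Over the fixed copy of $\Delta$, the curve
consists of a body, on which $\CC^*$ acts trivially, and a tail $\PP^1$
attached at $\infty$, with all the points of $S$ at $0$. By
lemma~\ref{lem:Z}, the integrand pushes forward from $\cZ$ to an equivariant
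class $\Omega$ on $\mathbb M$. We may assume that it has degree
$\dim\mathbb M-1$. Localisation gives
\begin{equation}\label{eq:master}
\pm\frac{N(w^+)-N(w^-)}{\lambda}+\int_\Delta\frac{\Omega}{e(N_\Delta)}=0 .
\end{equation}

Over $\Delta$, the space $\cZ$ and its virtual class split into products
$\cZ'\times_M\cZ''$, with degrees $D'$ on the body and $D''$ on the tail.
Suppose that such a product is non-empty. Then $D''>0$ by (ii), since the
tail has weight $1$. At least $K-K_0$ of the $Y_j$ have $\ell D'$ points on
the body and $\ell D''$ on the tail, so $\cZ'$ and $\cZ''$ are proper. For a
fixed tail, $\cZ''$ has virtual dimension $\dim M+2D''-|S|$. Its virtual
class therefore pushes forward to an element of $H^*(M)[z]$ of degree
$|S|-2D''$, where $z$ is the tangent weight of the tail. In our family $z$
is replaced by $\pm\lambda$ plus a class on $\Delta$, and the body does not
involve $\lambda$. So $\Omega|_\Delta$ has degree at most $|S|-2$ in
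$\lambda$. The last term of~\eqref{eq:master} is then $O(\lambda^{-2})$, and
$N(w^+)=N(w^-)$.
\end{proof}

Let $\CC^*$ act on $\PP^1$ with tangent weight $z$ at $0$, and let $\zeta$
be the coordinate. We write $e^z$ for the character of weight $z$. A fixed
quasimap from $(\PP^1,\infty)$ is constant away from $0$, equal to some
$E\in M$. On the affine line it is the Rees module $\bigoplus E_i\zeta^i$ of
a filtration of $E$, and the same holds in families. So the fixed locus in
degree $D$ is the projective scheme $\pi:F_D\to M$ of filtrations with
$\deg E_\bullet=D$, up to shift of the index. The fibre at $0$ is
$\cF_0=\bigoplus(E_i/E_{i-1})e^{-iz}$. By localisation on $\PP^1$, the
virtual tangent space relative to $M$ is
\begin{equation}\label{eq:T}
\cT=\frac{\chi(E,E)-\chi(\cF_0,\cF_0)}{1-e^{-z}} .
\end{equation}
Its invariant part $\sum\chi(E_{i-1},E_i/E_{i-1})$ is the relative tangent
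complex of $\pi$. Filtered sheaves on a curve are unobstructed, so $F_D$ is
smooth of the expected dimension. Let $\cT^{\rm mov}$ be the moving part of
$\cT$. For $f\in\bA$ define
\begin{equation}\label{eq:defI}
\cI(f)=\sum_{D\geq0}q^D\,\pi_*\Big(\frac{f(\cF_0)}{e(\cT^{\rm mov})}\Big)
\in H^*(M)[z,z^{-1}][[q]].
\end{equation}
The map $\cI$ preserves degrees, and $\cI(f)\equiv f|_M\pmod q$.

Fix homogeneous elements $f_i\in\bA$ which restrict to a basis of $H^*(M)$,
and put $f_t=\sum t_if_i$.

\begin{prop}\label{prop:poly}
There is a formal series $\sigma(t)\in H^*(M)[[q,t]]$, with $\sigma(0)=0$
and $\sigma(t)\equiv f_t|_M\pmod q$, such that for all $f\in\bA$ the series
$R_{\sigma(t)}\,\cI(fe^{f_t/z})$ has no negative powers of $z$.
\end{prop}

\begin{proof}
Define $\tilde R_{t',t}$ as in~\eqref{eq:R}, using the spaces
$\cQ_{2+k|l}(D)$ with coefficient $q^D/k!\,l!$. We insert $t'\in H^*(M)$ at
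the $k$ extra heavy points and $f_t$ at the $l$ light points. By
proposition~\ref{prop:wall}, $\tilde R_{t',0}=R_{t'}$.

On $\cG_l(D)$ insert $f$ at $0\in\PP^1$ and $f_t$ at the light points, and
push forward to $M$ by the heavy point. By lemma~\ref{lem:proper} the result
is a polynomial in $z$. We compute it by virtual
localisation~\cite{GP,CKL}. A fixed object consists of a point of some
$F_{D'}$, some light points at $0$, and possibly an object of some
$\cQ_{2|l'}(D-D')$ attached at $\infty$. Each light point at $0$ has normal
weight $z$, and smoothing the node has weight $-z-\bar\psi$. So the sum with
coefficients $q^D/l!$ is $\tilde R_{0,t}\,\cI(fe^{f_t/z})$.

It remains to find $\sigma$ with $\tilde R_{0,t}=\tilde R_{\sigma(t),0}$. We
use the unfolding argument of~\cite{HM}. For any third marked point, heavy
or light, $\bar\psi_1$ is the divisor of nodes separating the first point
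from the second and third. So each derivative $\partial$ in $t'$ or $t$
satisfies $-z\partial\tilde R=C_\partial\tilde R$, with $C_\partial$
independent of $z$. Equality of mixed derivatives shows that the
$C_\partial$ commute in the graded sense. Modulo $q$ they are cup products.

Write $C_b$ for the operator of the heavy direction $b\in H^*(M)$. The map
$b\mapsto C_b1$ is invertible, so there is $v_i(t',t)\equiv f_i|_M\pmod q$
with $C_{\partial/\partial t_i}1=C_{v_i}1$. Both operators commute with all
the $C_b$, so they are equal. Hence $\tilde R_{\sigma_s,(1-s)t}$ is
independent of $s$, where $\sigma_s$ is the formal solution of
\[
\frac{d\sigma_s}{ds}=\sum_i t_i\,v_i(\sigma_s,(1-s)t),\qquad \sigma_0=0 .
\]
Take $\sigma=\sigma_1$.
\end{proof}

\section{Computation of $\cI$}\label{sec:I}

We first define two series which depend only on $r$. Take variables
$a_1,\dots,a_r$ and a polynomial $\tau(w)=\sum_{m=2}^r\tau_mw^m$, and put
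$\kappa=(-q)^r$. Fix $N\geq1$. Introduce unknowns $y_i$, indexed by
$i=(k,j)$ with $1\leq k\leq r$ and $0\leq j<N$. Put $b_k=a_k-Nz$,
$B(w)=\prod(w-b_k)$ and $Q(w)=\prod(w-y_i)$. The \emph{Bethe equations} are
$\cE_i=1$, where
\begin{equation}\label{eq:bethe}
\cE_i=-e^{\tau'(y_i)-\tau'(y_i-z)}\,
\frac{B(y_i)\,B(y_i-z)\,Q(y_i-z)}{\kappa\,Q(y_i+z)} .
\end{equation}
Use the coordinates $\eta_{kj}=y_{k,j+1}-y_{kj}+z$, where $y_{kN}=b_k$. The
equations read $\eta_{kj}=\kappa\,\eta_{k,j-1}\cdot(\text{unit})$, with
$\eta_{k,-1}=1$. So they have a unique solution in
$\QQ(a,z)[[\kappa,\tau]]$ with $y_{kj}\equiv a_k-jz\pmod\kappa$. For this
solution $\eta_{kj}$ is $\kappa^{j+1}$ times a unit.

\begin{defn}\label{def:WH}
At this solution, define $W(a,\tau)$ and $\cH(a,\tau)$ by
\begin{gather*}
W|_{\kappa=0}=\sum_k\tau(a_k),\qquad
\kappa\,\partial_\kappa W=\sum_{k,j}(a_k-jz-y_{kj}),\\
\cH=\frac{\prod_{i,i'}(y_i-y_{i'}+z)}{\prod_{i\neq i'}(y_i-y_{i'})}\;
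\prod_{i,k}\frac{b_k+z-y_i}{y_i-b_k}\;
\det\Big(-\frac{\partial\log\cE_i}{\partial y_{i'}}\Big).
\end{gather*}
The proof of theorem~\ref{thm:I} shows that $\cH\equiv1\pmod\kappa$, and
that increasing $N$ changes $W$ and $\cH$ only by $O(\kappa^{N+1})$. We use
the same letters for their limits as $N\to\infty$.
\end{defn}

Let $\boldsymbol\eta_i=\eta_i+\xi_i+m_i[\Sigma]$ be the class of the
universal divisor over the symmetric product $\Sigma^{(m_i)}$.

\begin{lem}\label{lem:sym}
Let $A$ and $\mathbf U$ be even power series in finitely many variables
$\eta_i$, with coefficients in a graded commutative $\QQ$-algebra
$\mathsf R$ and in $H^*(\Sigma)\otimes\mathsf R$ respectively. The linear
terms of $U$ may involve logarithms of units. Then
\[
\sum_{m}\prod_i\zeta_i^{m_i}\int_{\prod\Sigma^{(m_i)}}
A(\eta)\exp\int_\Sigma\mathbf U(\boldsymbol\eta)
=\Big(A\det(\delta_{ij}-\eta_i\partial_i\partial_jU)^{g-1}\Big)(\eta^*)\,
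\exp\int_\Sigma\mathbf W .
\]
Here $\eta^*$ solves $\eta_i=\zeta_ie^{\partial_iU}$, and $\mathbf W$ is the
corresponding critical value of
$\mathbf U+\sum(\eta_i\log\zeta_i-\sfl(\eta_i))$.
\end{lem}

\begin{proof}
Write $\mathbf U=U+U_1+U_2[\Sigma]$ according to the degree in $\Sigma$.
Then
\[
\int_\Sigma\mathbf U(\boldsymbol\eta)=U_2+\sum m_i\partial_iU+
\int_\Sigma\Big(\sum\xi_i\,\partial_iU_1
+\frac12\sum\xi_i\xi_j\,\partial_i\partial_jU\Big).
\]
By~\cite{Mac}, $\int_{\Sigma^{(m)}}F$ is the coefficient of $\eta^m$ in
$\eta^g\int_{\Jac}F\exp(-\frac1{2\eta}\int_\Sigma\xi^2)$. The integral over
the Jacobians is Gaussian, with matrix
$G_{ij}=\partial_i\partial_jU-\delta_{ij}/\eta_i$. So the term indexed by $m$
is $\zeta^m$ times the coefficient of $\eta^m$ in
\[
A\,e^{\sum m_i\partial_iU}\det(\delta_{ij}-\eta_i\partial_i\partial_jU)^g
\exp\Big(U_2-\frac12\int_\Sigma\sum(G^{-1})_{ij}\,
\partial_iU_1\,\partial_jU_1\Big).
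\]
Now apply the Lagrange--Good formula~\cite{Good},
\[
\sum_m\zeta^m[\eta^m]\,Fe^{\sum m_i\partial_iU}
=\big(F/\det(\delta_{ij}-\eta_i\partial_i\partial_jU)\big)(\eta^*).
\]
Expanding the critical value to second order in $U_1+U_2[\Sigma]$ shows that
the last exponent, evaluated at $\eta^*$, is $\int_\Sigma\mathbf W$.
\end{proof}

Let $\btau_2,\dots,\btau_r$ be general elements of $H^*(\Sigma)$, with
formal coordinates. The Taylor coefficients of
$\exp\int_\Sigma\sum\btau_mp_m$ span $\bA$, so it is enough to compute $\cI$
on this series. Represent $n\in\ZZ^r/\ZZ(1,\dots,1)$ by a rational vector
with $\sum n_k=0$, and put
\begin{multline}\label{eq:Zn}
Z_n=q^{-r\sum n_k\delta_k}\prod_{n_k>n_l}\ \prod_{i=1}^{n_k-n_l}
\frac{\se(\bx_k-\bx_l+iz)}{\se(\bx_l-\bx_k-(i-1)z)}\\
\times\cH(x+nz,\tau)^{g-1}\exp\int_\Sigma W(\bx+nz,\btau).
\end{multline}
Rational functions of $x$ and $z$ are expanded at $z=\infty$. For the orbit
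$O$ of $n$ under the symmetric group, put $\|O\|=\max n_k-\min n_k$.

\begin{thm}\label{thm:I}
For each orbit $O$ and each $D$ there is a unique
$Z_{O,D}\in\bA((z^{-1}))[[\btau]]$ whose pull-back to every $X_\delta$ is
the coefficient of $q^D$ in $\sum_{n\in O}Z_n$. Moreover
\[
\cI\Big(\exp\int_\Sigma\sum_m\btau_mp_m\Big)
=\sum_{D\geq0}q^D\sum_{\|O\|\leq D}Z_{O,D}|_M .
\]
\end{thm}

\begin{proof}
Uniqueness is lemma~\ref{lem:split}, which also recovers each coefficient of
$Z_{O,D}$ from finitely many values of $\delta$.

The ranks of a filtration correspond to an orbit $O$, by
$\rk E_i=\#\{k:n_k\geq-i\}$ for an integral representative $n$. Exactly
$\|O\|$ of the $E_i$ have rank different from $0$ and $r$. So
$\|O\|\leq\deg E_\bullet$ when $E$ is stable. Consider the smooth stack of
all filtered bundles $E\in\fB$ of type $O$ and degree $D$. It is projective
over each bounded open part of $\fB$, because the degrees of subsheaves are
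bounded above there. Define $Z_{O,D}$ by pushing forward the integrand
of~\eqref{eq:defI} to $\fB$. The formula for $\cI$ is then clear, and we
have to compute the pull-back to $X_\delta$.

We use base change and virtual localisation~\cite{GP} for the torus acting
on $E=\bigoplus L_k$. A fixed filtration is given by some $n\in O$ and, for
each $k$, by effective divisors $\Gamma_{k0}\geq\Gamma_{k1}\geq\cdots$ which
are eventually zero:
\[
E_i=\bigoplus_{n_k\geq-i}L_k(-\Gamma_{k,i+n_k}).
\]
The fixed components are the products $\prod\Sigma^{(m_{kj})}$, where
$m_{kj}=\deg(\Gamma_{kj}-\Gamma_{k,j+1})$. By~\eqref{eq:deg} their degree is
$-r\sum n_k\delta_k+r\sum(j+1)m_{kj}$. Up to relative order $\kappa^{N+1}$,
we may assume that $\Gamma_{kN}=0$ for all $k$.

Both $\cT$ and the $p_m$ are unchanged by twisting, so we may use normalised
Chern roots. Put $\mathbf a_k=\bx_k+n_kz$. Let $\mathcal A$, $\mathcal B$
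and $\mathcal Y$ be the sums of line bundles with Chern roots $\mathbf a_k$,
$\mathbf b_k=\mathbf a_k-Nz$ and
$\mathbf y_{kj}=\mathbf a_k-jz-[\Gamma_{kj}]$ for $j<N$. Then
$\cF_0=(1-e^{-z})\mathcal Y+\mathcal B$, and~\eqref{eq:T} is
$R\Gamma(\Sigma,-)$ applied to
\begin{equation}\label{eq:char}
\frac{E^*E-\mathcal A^*\mathcal A}{1-e^{-z}}
+\Big((e^z-1)\,\mathcal Y^*\mathcal Y+e^z\,\mathcal Y^*\mathcal B
-\mathcal B^*\mathcal Y\Big).
\end{equation}
By~\eqref{eq:e}, the first term contributes the double product
in~\eqref{eq:Zn}.

The classes $\boldsymbol\eta_{kj}=\mathbf y_{k,j+1}-\mathbf y_{kj}+z$ are
the universal divisors. The invariant part of the second term
of~\eqref{eq:char} is $\sum_i(e^{\boldsymbol\eta_i}-1)$, which gives the
tangent bundle of the fixed component. Write the rest as
$\sum_vc_ve^{\mathbf v}$, where the $v$ are linear forms in $a,y,z$. This
sum vanishes at $\eta=0$, since then $\cF_0=\mathcal A$. By~\eqref{eq:e},
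the remaining sum of integrals is that of lemma~\ref{lem:sym}, with
$\zeta_{kj}=q^{r(j+1)}$, $A=\prod_vv^{(g-1)c_v}$ and
\[
U=-\sum_vc_v\,\sfl(v)+\sum_i\big(\tau(y_i)-\tau(y_i-z)\big)+\sum_k\tau(b_k).
\]
The series $\mathbf U$ is obtained by substituting $\mathbf a$ and $\btau$
for $a$ and $\tau$.

Let $\mathcal W=U+\sum(\eta_i\log\zeta_i-\sfl(\eta_i))$. Since
$\sum(j+1)\eta_{kj}=\sum(a_k-jz-y_{kj})$, differentiation gives
\[
e^{\partial\mathcal W/\partial y_i}=
\frac{e^{\tau'(y_i)-\tau'(y_i-z)}}{q^r}
\prod_{i'\neq i}\frac{y_i-y_{i'}-z}{y_i-y_{i'}+z}\,
\prod_k(b_k+z-y_i)(y_i-b_k)=\cE_i .
\]
So the critical point solves the Bethe equations. The critical value has the
constant term and the $\kappa$-derivative required of $W$. The change of
variables from $y$ to $\eta$ has determinant $\pm1$, so
\[
\prod_vv^{c_v}\det(\delta_{ii'}-\eta_i\partial_i\partial_{i'}U)
=\prod_vv^{c_v}\prod_i\eta_i\,
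\det\Big(-\frac{\partial^2\mathcal W}{\partial y_i\,\partial y_{i'}}\Big)
=\cH .
\]
Thus the fixed components belonging to $n$ contribute $Z_n$. The left hand
side is $1$ at $\eta=0$. Finally, the data for $N+1$ reduce to those for $N$
on setting $\eta_{kN}=0$, and $\eta_{kN}=O(\kappa^{N+1})$ at the critical
point. This proves the claims in definition~\ref{def:WH}.
\end{proof}

At $\tau=0$ the Bethe roots can be eliminated. Let $P(w)=\prod(w-a_k)$. By
successive approximation, there is a unique monic polynomial
$T\equiv P\pmod\kappa$ of degree $r$ such that, for $k=1,\dots,r$,
\begin{equation}\label{eq:hill}
T(a_k)=\sum_{\pm}\cfrac{\kappa}{T(a_k\pm z)-
\cfrac{\kappa}{T(a_k\pm2z)-\cdots}}\ .
\end{equation}

\begin{prop}\label{prop:toda}
At $\tau=0$, the series $z\kappa\,\partial_\kappa W$ is the coefficient of
$w^{r-2}$ in $T-P$. Moreover $\cH=\det(\partial T/\partial P)^{-1}$, where
the Jacobian is taken with respect to the coefficients.
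\end{prop}

\begin{proof}
Write $F^\pm(w)=F(w\pm z)$. Put $Y=QB/Q^+$ and $G=BB^-Q^-+\kappa Q^+$, so
that
\[
Y^-+\kappa/Y=G/(QB).
\]
The Bethe equations say that $Q$ divides $G$. For now let $T$ be the
polynomial part of $Y$. Expansion at $w=\infty$ gives the formula for $W$.
We also have
\begin{equation}\label{eq:small}
Q(b_k+mz)=\kappa^{N-m+1}\cdot(\text{unit}),\qquad 1\leq m\leq N.
\end{equation}
So $Y+\kappa/Y^+-T$ has poles only at the zeros of $B^+$, with residues
$O(\kappa^{N+1})$. In the limit $N\to\infty$, the values $Y_j=Y(a_k+jz)$
satisfy $Y_j+\kappa/Y_{j+1}=T(a_k+jz)$. They are units for $j>0$ and are
divisible by $\kappa$ for $j\leq0$. Iterating in both directions from $j=0$
gives~\eqref{eq:hill}.

For the determinant, return to finite $N$ and put $\mu=rN$. Let $\cP_m$ be
the space of polynomials of degree less than $m$, and let $\res$ denote the
resultant. We may ignore signs, since both sides are $1$ at $\kappa=0$. Let
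$\bar G\in\cP_\mu$ be the remainder of $G$ modulo $Q$. We have
$G(y_i)=\kappa Q^+(y_i)(1-\cE_i)$, and the product of the Bethe equations is
$\prod_iB(y_i)B^-(y_i)=\pm\kappa^\mu$. Hence
\begin{equation}\label{eq:HJ}
\cH=\pm\res(Q,B)^{-2}\det(\partial\bar G/\partial Q).
\end{equation}

Vary $Y=QB/\tilde Q^+$ at $\tilde Q=Q$, with independent variations
$\dot Q$, $\dot B$, $\dot{\tilde Q}$ of the three monic polynomials. Then
$\dot Y=\Omega/(Q^+)^2$ with $\Omega\in\cP_{2\mu+r}$. The map from the
variations to $\Omega$ has determinant $\pm\res(Q,B)\res(QB,Q^+)\neq0$. Put
$\cD\Omega=B^2\Omega^--\kappa\Omega$. The variation of $Y^-+\kappa/Y$ is
\[
\frac{\cD\Omega}{Q^2B^2}=\frac X{Q^2}+\frac{X'}{B^2},\qquad
X\in\cP_{2\mu+r},\quad X'\in\cP_{2r}.
\]
We compute $\det(\Omega\mapsto X)$ in two ways.

First write $X=X_0+X_1Q+X_2Q^2$ with $X_0,X_1\in\cP_\mu$. The Bethe equations
give $X_0\equiv Q^-B^-(\dot Q-\dot{\tilde Q})\pmod Q$. When
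$\dot{\tilde Q}=\dot Q$, we have $X_1\equiv B^{-1}\dot{\bar G}\pmod Q$ and
$X_2=\dot T^-$. So the map from the variations to $X$ has determinant
\[
\pm\res(Q^-B^-,Q)\,\res(Q,B)^{-1}\det(\partial\bar G/\partial Q)\,
\det(\partial T/\partial P),
\]
the last Jacobian being taken along $\bar G=0$. Since
$\res(Q^-B^-,Q)=\res(QB,Q^+)$, equation~\eqref{eq:HJ} gives
\[
\det(\Omega\mapsto X)=\pm\,\cH\det(\partial T/\partial P).
\]

For the second computation, define a map from polynomials to polynomials
modulo $B^2$ by
\[
\Xi F=\sum_{m\geq0}\frac{\kappa^mF(w+mz)}{B(w+z)^2\cdots B(w+mz)^2}.
\]
By telescoping, $\Xi\cD=0$. For $s\in\cP_{2r}$, the map
$(\Omega,s)\mapsto\cD\Omega+s$ is unitriangular. So the determinant of
$(\Omega,s)\mapsto\cD\Omega+Q^2s$ can be written as either side of
\[
\res(Q,B)^4\det(\Omega\mapsto X)=
\pm\det\big(s\mapsto\Xi(Q^2s)\big)\big/\det(\Xi|_{\cP_{2r}}).
\]
By~\eqref{eq:small}, $\Xi(Q^2s)\equiv Q^2s\pmod{\kappa^{N+1}}$, so the
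numerator is congruent to the unit $\res(Q,B)^4$. Next,
$(z\kappa\partial_\kappa+w)\,\Xi(w^i)=\Xi(w^{i+1})$ and $\Xi(B^2-\kappa)=0$.
Thus $z\kappa\partial_\kappa\log\det(\Xi|_{\cP_{2r}})$ is the difference
between the traces of $w$ modulo $B^2-\kappa$ and modulo $B^2$. This is
zero, so the denominator is $1$. Therefore
$\cH\det(\partial T/\partial P)\equiv1\pmod{\kappa^{N+1}}$ for every $N$.
\end{proof}

\section{Quantum cohomology ring of $M$}\label{sec:quantum}

Define an operator $\mathbf N$ on $H^*(M)$, with coefficients in
$\QQ[z,z^{-1}][[q,t]]$, by
\[
(1+\mathbf N)(f_i|_M)=\cI(f_i\,e^{f_t/z}).
\]
It vanishes at $q=t=0$, and all its coefficients are given by
theorem~\ref{thm:I}. Let $[\,\cdot\,]_-$ denote the part with negative powers
of $z$.

\begin{thm}\label{thm:main}
Let $g\geq2$, $r\geq2$ and $\gcd(r,d)=1$. Put
\[
\mathbf R=1-[\mathbf N]_-+\big[[\mathbf N]_-\mathbf N\big]_-
-\Big[\big[[\mathbf N]_-\mathbf N\big]_-\mathbf N\Big]_-+\cdots,
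\]
and let $-\mathbf C$ be the coefficient of $z^{-1}$ in $\mathbf R$. Then
$\sigma(t)=\mathbf C(1)$ is an invertible formal change of coordinates with
$\sigma(0)=0$, and
\[
R_{\sigma(t)}=\mathbf R,\qquad
\frac{\partial\sigma}{\partial t_i}\star_{\sigma(t)}a
=\frac{\partial\mathbf C}{\partial t_i}(a)\quad\text{for all }a\in H^*(M).
\]
In particular, the series~\eqref{eq:Zn} determine all genus zero
Gromov--Witten invariants of $M$, with arbitrary insertions and descendants.
\end{thm}

\begin{proof}
Take $\sigma$ from proposition~\ref{prop:poly}. It is invertible because it
is so modulo $q$. The operator $R=R_{\sigma(t)}$ is $1+O(z^{-1})$, and the
proposition gives $[R(1+\mathbf N)]_-=0$. Thus $R=1-[R\,\mathbf N]_-$.
Iterating this identity gives $R=\mathbf R$. By the string equation,
$R_\sigma(1)=1-\sigma/z+\cdots$, so $\sigma=\mathbf C(1)$. The formula for
the product is the coefficient of $z^0$ in~\eqref{eq:ode}. The product gives
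the primary invariants, and the topological recursion relations and the
divisor equation give the descendants.
\end{proof}

We now specialise to the small quantum product. For $f\in\bA$, let $\Phi(f)$
be the coefficient of $z^0$ in $\mathbf R|_{t=0}\,\cI(f)$. The map $\Phi$
preserves degrees, and $\Phi(f)\equiv f|_M\pmod q$. So for $a\in H^*(M)[q]$
there is a unique $\QQ[q]$-linear combination $\hat a$ of the $f_i$ with
$\Phi(\hat a)=a$.

\begin{cor}\label{cor:small}
The map $\Phi:\bA[q]\to(H^*(M)[q],\star)$ is a surjective ring homomorphism.
Hence
\[
a\star b=\Phi(\hat a\,\hat b)\qquad\text{for all }a,b\in H^*(M).
\]
If $\rho\in\bA$ is a relation in $H^*(M)$, then $\rho-\widehat{\Phi(\rho)}$
is a quantum relation with leading term $\rho$. These relations span
$\ker\Phi$ over $\QQ[q]$.
\end{cor}

\begin{proof}
Put $\Pi(f)=R_{\sigma(t)}\cI(fe^{f_t/z})$. Proposition~\ref{prop:poly} and
its proof remain valid if we add to $f_t$ a multiple of any given
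$f'\in\bA$. Differentiating in that direction and using~\eqref{eq:ode}, we
get
\[
z\,\partial\,\Pi(f)=\Pi(f'f)-(\partial\sigma)\star_\sigma\Pi(f).
\]
At $z=0$ and $t=0$ this reads $\Phi(f'f)=(\partial\sigma)\star\Phi(f)$. For
degree reasons $\Phi(1)=1$, so $\partial\sigma=\Phi(f')$. Thus $\Phi$ is
multiplicative. The other statements follow from the definition of $\hat a$.
\end{proof}

\begin{rem}
For degree reasons $R_0\,\cI(1)=1$. So $\cI(1)$ is Givental's function
$J=R_0^{-1}(1)$, which is characterised by
\[
(J,a)=(1,a)+\sum_{D>0}q^D\Big\langle\frac a{z(z-\bar\psi)}\Big\rangle_D .
\]
By proposition~\ref{prop:toda}, $J$ is computed in every rank from the
continued fraction~\eqref{eq:hill}.
\end{rem}

\section{The case of rank two}\label{sec:two}

Let $r=2$. Write $\mathbf h=\bx_1-\bx_2=h+2\sum\gamma_i\otimes\phi_i
+\delta[\Sigma]$, where $\delta$ is now an odd integer, and put
$\omega=\sum_{i\leq g}\phi_i\phi_{i+g}$. The generators of $\bA$ used
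in~\cite{M1} pull back to
\[
\alpha=4\omega-\delta h,\qquad\beta=h^2,\qquad\psi_i=-h\phi_i,
\]
and $\gamma=-2\sum\psi_i\psi_{i+g}$ pulls back to $-2\omega h^2$.

For degree reasons $\Phi$ fixes $\alpha$ and the $\psi_i$. For $g\geq3$ it
also fixes $\beta$, because $\dim F_1=2g-1<\dim M$. In that case $\Phi$ sends
a monomial to the corresponding quantum product, expressed as an ordinary
cohomology class. This is the map sought in~\cite{M3}.

For $a=(h/2,-h/2)$, write $T=w^2-u(h)/4$. Then~\eqref{eq:hill} is the
continued fraction for the characteristic value of the Mathieu equation:
\[
h^2-u=\sum_\pm\cfrac{16q^2}{(h\pm2z)^2-u-\cfrac{16q^2}{(h\pm4z)^2-u-\cdots}}
\ ,\qquad u=h^2+\frac{8q^2}{h^2-z^2}+O(q^4).
\]
By proposition~\ref{prop:toda}, at $\tau=0$ we have
\[
2zq\,\partial_qW=h^2-u,\qquad \cH=2h/u'(h).
\]
For $\tau=\tau_2w^2$, equation~\eqref{eq:bethe} shows that one replaces $q$
by $qe^{-z\tau_2}$ and adds $\tau_2h^2/2$ to $W$. So $u$ alone determines the
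whole genus zero theory.

Write $n$ for the integer $n_1-n_2$. Taking $W$ at $\tau=0$, define $v_n(h)$
for $n\geq0$ by
\[
e^{v_n}=(-q)^{-n}\,e^{W'(h+nz)-sh}\prod_{i=1}^{n}(h+(i-1)z)(h+iz),
\]
and put $v_{-n}(h)=-v_n(-h)$.

\begin{thm}\label{thm:two}
For $r=2$ and $b\geq0$,
\[
\int_MJ\,\beta^be^{s\alpha+t\gamma}=\sum_{n\in\ZZ}\ \Res_{h=0}
\Big(\frac{2(-1)^n}{h\,u'(h+nz)}\Big)^{g-1}
\frac{(4v_n'+2th^2)^g}{4\sinh v_n}\,h^{2b}\,dh .
\]
The residues are taken after expanding in $q$, and the $n$-th term is
$O(q^{|n|})$.
\end{thm}

\begin{proof}
At $\btau=0$, formulae~\eqref{eq:e} and~\eqref{eq:Zn} give
\begin{equation}\label{eq:Z2}
Z_n\,e^{s\alpha}=\cH_n^{g-1}\exp(\delta v_n-4\omega v_n'),\qquad
\cH_n=\frac{(-1)^n\,2h}{u'(h+nz)} .
\end{equation}
In particular $Z_0=\cH_0^{g-1}e^{s_1\alpha+t_1\gamma}$, where $s_1=-W'/h$ and
$t_1=2(W''-W'/h)/h^2$ are series in $\beta$. Thaddeus' intersection
numbers~\cite{T1} can be written as
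\[
\int_M\beta^be^{s\alpha+t\gamma}
=-\Res_{h=0}\frac{(2th^2-4s)^g}{4\sinh sh}\,h^{2b+2-2g}\,dh .
\]
Replacing $(s,t)$ by $(s+s_1,t+t_1)$ and multiplying by $\cH_0^{g-1}$ gives
the term $n=0$.

Let $n>0$ and $f\in\bA$. We claim that
\begin{equation}\label{eq:flip}
\sum_Dq^D\int_Mf\,Z_{\{\pm n\},D}
=(-1)^g\sum_{\delta<0}\ \Res_{h=0}\ h^{2-2g}\,dh\int_{\Jac}f_\delta\,Z_n .
\end{equation}
The first non-zero step of a filtration of this type is a line bundle $L$.
Fix its degree, and push the integrand forward to a class $\Upsilon$ on the
smooth stack of pairs $L\subset E$. By~\cite{T1}, the smooth projective
moduli spaces of stable pairs run from the empty set to the space of pairs
with $E$ stable. The walls between them consist of the pairs
$L\subset L_1\subset L_1\oplus L_2$ with $\delta=\deg L_1-\deg L_2<0$. These
have stabiliser $\CC^*$, and crossing the wall adds the projectivisation of
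$H^1(L_1L_2^{-1})$, which has weight $h$. By the wall-crossing
formula~\cite{GK}, the integral of $\Upsilon$ increases by
$\Res_{h=0}\int_{\rm wall}\Upsilon/e(\mathcal N)$, where $\mathcal N$ is the
moving part of the tangent complex of the stack of pairs.

The part of $\mathcal N$ coming from $\fB$ contributes
$\se(\mathbf h)\se(-\mathbf h)=(-1)^gh^{2-2g}$. Now localise $\Upsilon$ on
the wall and sum over $\deg L$. The remaining factors are exactly the
contributions, in the proof of theorem~\ref{thm:I}, of the fixed filtrations
with $L\subset L_1$. These add up to $Z_n$, which proves~\eqref{eq:flip}.

Finally insert~\eqref{eq:Z2} in~\eqref{eq:flip}, and use
$\int_{\Jac}e^{c\omega}=c^g$ and
$\sum_{\delta<0}e^{\delta v_n}=1/(2\sinh v_n)$, the sum being over odd
$\delta$. We get twice the $n$-th term of the statement. The terms $n$ and
$-n$ are equal, by the substitution $h\mapsto-h$.
\end{proof}

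\begin{ex}
Let $g=2$ and $z=1$, and pair $J$ with the point class $\gamma/4$. Modulo
$q^4$, the terms with $|n|=0,1,2,3$ contribute $1+8q^2$, $4q+11q^3$, $q^2$
and $q^3/9$. Their sum is $1+4q+9q^2+\frac{100}9q^3$. This agrees with
Givental's series $\sum(2D)!^2\,q^D/D!^6$ for the intersection of two
quadrics in $\PP^5$~\cite{Giv}.
\end{ex}

A programme of Siebert and Tian, described in~\cite{M1}, calls for a
recursion in $g$. For invariants of the generators one is given
in~\cite{M3}. We obtain one for arbitrary classes. Let $g\geq3$, and use
primes for the objects of genus $g-1$, \emph{with $q$ replaced by $-q$}.
Regard $\bA'$ as the subalgebra of $\bA$ which omits $\psi_g$ and
$\psi_{2g}$. By the intersection numbers of~\cite{T1}, multiplication by
$\psi_g$ induces an injection $\iota:H^*(M')\to H^*(M)$.

\begin{cor}
We have $R_0\circ\iota=\iota\circ R_0'$. Moreover
\[
\iota(a)\star\Phi(f)=\iota\big(a\star'\Phi'(f)\big)
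\qquad\text{for all }a\in H^*(M')\text{ and }f\in\bA'.
\]
\end{cor}

\begin{proof}
Take $\btau_2$ without components along $\gamma_g$ and $\gamma_{2g}$. We
have $2p_2=\mathbf h^2$ and $2\,\partial W/\partial\tau_2=u$. So inserting
$\psi_g$ multiplies $Z_n$ by the corresponding K\"unneth component of
$u(\mathbf h+nz)$, namely
\[
\psi_g\,\frac{u'(h+nz)}{2h}=(-1)^n\,\psi_g\,\cH_n^{-1},
\]
with $q$ replaced by $qe^{-z\tau_2}$. This lowers the exponent of $\cH_n$ by
one. Also $\psi_g$ kills the term $\phi_g\phi_{2g}$ of $\omega$, and $Z_n$
involves only powers $q^D$ with $D\equiv n\pmod2$. Theorem~\ref{thm:I}
therefore gives $\cI(\psi_gf)=\iota\,\cI'(f)$ for all $f\in\bA'$.

The series $R_0'\,\cI'(f)$ generate $H^*(M')[z][[q]]$ over $\QQ[z][[q]]$. So,
by proposition~\ref{prop:poly}, the operator $R_0\,\iota\,(R_0')^{-1}$ has no
negative powers of $z$. It is also $\iota+O(z^{-1})$, so it equals $\iota$.
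It follows that $\Phi(\psi_gf)=\iota\,\Phi'(f)$, and
corollary~\ref{cor:small} gives the formula for the product.
\end{proof}

\end{document}
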